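\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PV}{P.V.}
\let\div\relax
\DeclareMathOperator{\div}{div}

\numberwithin{equation}{section}

\title[Partial regularity of stable solutions]{Partial regularity of stable solutions to semilinear elliptic equations for the fractional Laplacian}
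\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable solutions to
\[
(-\Delta)^s u=f(u)\quad\text{in }\Omega\subset\R^n,
\]
with $s\in(0,1)$, in the dimensions where they may be unbounded. For every nonnegative, nondecreasing and convex $f\in C^2$, we prove that the singular set has Hausdorff dimension at most $n-4-2s$, and that its rectifiable part has codimension at least $2(s+2+\sqrt{2(s+1)})$. Rounded up to an integer, the second bound is optimal for the half-Laplacian, and for all $s$ outside three short intervals. The codimension previously available for general convex $f$ tends to zero with $s$.

Both results rest on a universal $W^{2,1}$ estimate for $f(u)$. It also gives $u\in H^{2+s}_{\rm loc}$ if $s>1/2$, and the optimal Sobolev regularity if $s\leq1/2$. All this applies to the extremal solution in any smooth bounded domain.
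\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the singularities of stable solutions to the equation
\begin{equation}
\label{Eq:Main}
\fl u=f(u)\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $s\in(0,1)$, and
\[
\fl u(x)=c_{n,s}\PV\int_{\R^n}\frac{u(x)-u(z)}{|x-z|^{n+2s}}\d z
\]
is normalized to have symbol $|\xi|^{2s}$.

The main source of such solutions is the Dirichlet problem
\begin{equation}
\label{Eq:Lambda}
\left\{\begin{array}{rcll}
\fl u&=&\lambda f(u)&\text{in }\Omega,\\
u&=&0&\text{in }\R^n\setminus\Omega,
\end{array}\right.
\end{equation}
in a smooth bounded domain, with
\begin{equation}
\label{Eq:Conditionsf}
f\in C^2([0,\infty))\text{ nondecreasing and convex},\quad f(0)>0,\quad\lim_{t\to+\infty}\frac{f(t)}{t}=+\infty.
\end{equation}
X.~Ros-Oton and J.~Serra \cite{RosOtonSerra} showed that, for $\lambda$ below a finite parameter $\lambda^*$, problem \eqref{Eq:Lambda} has a minimal solution $u_\lambda$, which is bounded and stable. As $\lambda\uparrow\lambda^*$, these functions increase and converge in $L^1$ to the \emph{extremal solution} $u^*$. For $s=1$, the study of its regularity was proposed by H.~Brezis and J.L.~V\'azquez \cite{BrezisVazquez,Brezis}.

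It is proved in \cite{RosOtonSerra} that $u^*$ is bounded if $n<4s$. For $f(u)=e^u$ and a class of symmetric domains, Ros-Oton \cite{RosOton} obtained boundedness under the condition
\begin{equation}
\label{Eq:RosOton}
\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}{2})}>\frac{\Gamma^2(\frac{n+2s}{4})}{\Gamma^2(\frac{n-2s}{4})}.
\end{equation}
T.~Sanz-Perela \cite{SanzPerela}, building on \cite{CapellaEtAl}, treated general nonlinearities, convex or not, when $\Omega$ is a ball and
\begin{equation}
\label{Eq:SanzPerela}
2\leq n<2\big(s+2+\sqrt{2(s+1)}\big).
\end{equation}
Without symmetry, an interior H\"older estimate for nonnegative convex $f$ was proved by X.~Cabr\'e and Sanz-Perela \cite{CabreSanzPerela} for $s=1/2$ and $n\leq4$, and recently by Y.~Xiao \cite{Xiao} in the whole range \eqref{Eq:RosOton}.

Let $m_s$ be the first dimension $n\geq2$ in which \eqref{Eq:RosOton} fails. It equals $8$ up to $s=0.28206\ldots$, then $9$ up to $s=0.63237\ldots$, and $10$ afterwards. For $n\geq m_s$, the function $-2s\log|x'|$, where $x=(x',x'')\in\R^{m_s}\times\R^{n-m_s}$, is a stable solution of \eqref{Eq:Main} with $f$ a multiple of $e^u$. In these dimensions the question is thus how large the \emph{singular set}
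\[
\Sigma(u)=\{x\in\Omega\,:\,u\text{ is unbounded in every neighborhood of }x\}
\]
can be, and the example shows that its dimension may reach $n-m_s$.

A.~Hyder and W.~Yang \cite{HyderYang} proved $\dim_\cH\Sigma\leq n-10s$ for the exponential. Y.~Peng and W.~Zou \cite{PengZou} reached the sharp bound $n-m_s$ for asymptotically exponential nonlinearities, as well as its analogue for regularly varying ones. In those cases the blow-ups solve a scale invariant equation, which has a monotonicity formula. No such tool is known for a general convex $f$. For these, \cite{PengZou} gives $\dim_\cH\Sigma\leq n-2sq_f$, with an exponent $q_f\geq1$ that can be equal to $1$. It also gives $u\in H^\sigma_{\rm loc}$ for $\sigma<s+\min\{2s,1\}$, from which the usual capacity argument yields codimension $2s+\min\{4s,2\}$. Both codimensions vanish as $s\to0$.

Our main result holds for every convex nonlinearity, and its codimensions do not degenerate. We denote by $k_s$ the first dimension $n\geq2$ in which \eqref{Eq:SanzPerela} fails.

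\begin{theorem}
\label{Th:Extremal}
Let $n\geq4$, $s\in(0,1)$, and let $f$ satisfy \eqref{Eq:Conditionsf}. Let $u^*$ be the extremal solution of \eqref{Eq:Lambda} in any smooth bounded domain. Then:
\begin{enumerate}[label=(\roman*)]
\item $\dim_\cH\Sigma(u^*)\leq n-4-2s$.
\item If $d>n-k_s$, then $\cH^d(\Sigma(u^*)\cap S)=0$ for every countably $d$-rectifiable set $S$.
\end{enumerate}
\end{theorem}

Here $d$ is an integer with $0\leq d\leq n$, and a set of negative dimension is empty. The number $k_s$ takes the values $7$, $8$, $9$, $10$, with jumps at $s=\frac52-\sqrt6$, $3-\sqrt7$, and $\frac72-\sqrt8$. It coincides with $m_s$ unless $s$ belongs to
\begin{equation}
\label{Eq:Intervals}
(0,\,0.0505\ldots]\ \cup\ (0.2820\ldots,\,0.3542\ldots]\ \cup\ (0.6323\ldots,\,0.6715\ldots],
\end{equation}
where $k_s=m_s-1$. For instance, $k_{1/2}=m_{1/2}=9$.

The theorem is local, and the only property of $u_\lambda$ that it uses is stability. From now on,
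\begin{equation}
\label{Eq:Hypf}
f\text{ is a nonnegative, nondecreasing, convex $C^2$ function}
\end{equation}
on $\R$ or on a half-line $[t_*,\infty)$. Solutions belong to the space $L^1_s$, with norm
\[
\norm{u}_{L^1_s}=\int_{\R^n}\frac{|u(x)|}{(1+|x|)^{n+2s}}\d x.
\]
A \emph{classical stable solution} of \eqref{Eq:Main} is a solution $u\in C^2(\Omega)\cap L^1_s$ such that
\begin{equation}
\label{Eq:Stability}
\int_\Omega f'(u)\xi^2\d x\leq[\xi]_{H^s}^2:=\int_{\R^n}|(-\Delta)^{s/2}\xi|^2\d x
\end{equation}
for all $\xi\in H^s(\R^n)$ with compact support in $\Omega$. We call $u$ a \emph{limit stable solution} if, for each ball $B\Subset\Omega$, it is the limit in $L^1_s$ of classical stable solutions of $\fl u_k=\lambda_kf(u_k)$ in $B$, with $\lambda_k\to1$. The extremal solution is of this kind. By \cite[Theorem~3.1]{PengZou}, so is every stable solution of locally finite energy in the sense of that paper, and in particular the logarithmic example above.

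\begin{theorem}
\label{Th:Main}
Let $n\geq4$, $s\in(0,1)$, and let $f$ satisfy \eqref{Eq:Hypf}. Then statements {\rm(i)} and {\rm(ii)} of Theorem~\ref{Th:Extremal} hold for every limit stable solution of \eqref{Eq:Main}.
\end{theorem}

In this class, (ii) is optimal for every $s$ outside \eqref{Eq:Intervals}. We do not prove the full bound $\dim_\cH\Sigma\leq n-m_s$: singular sets of larger dimension which are purely unrectifiable are excluded only to the extent given by (i). Nor do we treat nonconvex nonlinearities.

Along the way we obtain a Sobolev estimate whose exponent does not depend on the dimension.

\begin{theorem}
\label{Th:Sobolev}
Let $n\geq4$, $s\in(0,1)$, and let $f$ satisfy \eqref{Eq:Hypf}. Let $u$ be a classical stable solution of \eqref{Eq:Main} in $B_1$. If $1/2<\tau\leq1$ and $\tau\geq s$, then
\[
\norm{u}_{H^{2+2s-\tau}(B_{1/2})}+\norm{f(u)}_{H^{2-\tau}(B_{1/2})}\leq C\norm{u}_{L^1_s}
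\]
for a constant $C$ depending only on $n$, $s$, and $\tau$.
\end{theorem}

Thus $u\in H^{2+s}_{\rm loc}$ if $s>1/2$, and $u\in H^\sigma_{\rm loc}$ for all $\sigma<\frac32+2s$ if $s\leq1/2$. The latter range is optimal; see Appendix~\ref{Sec:Example}. In particular, stable solutions have more than $3/2$ derivatives in $L^2$ however small the order of the operator is.

The proofs are built on two estimates. The first one, which is the main novelty, concerns the pure second derivatives of the right-hand side. We write $w_\pm=\max\{\pm w,0\}$.

\begin{proposition}
\label{Prop:Hessian}
Let $n$, $s$, $f$, $u$ be as in Theorem~\ref{Th:Sobolev}, and let $h=f(u)$. Then, for every unit vector $e$,
\begin{equation}
\label{Eq:Hessian}
\norm{h}_{W^{2,1}(B_{1/2})}^2+\int_{B_{1/2}}\int_{B_{1/2}}\frac{(h_{ee})_+(x)\,(h_{ee})_-(z)}{|x-z|^{n-2s}}\d x\d z\leq C\norm{u}_{L^1_s}^2,
\end{equation}
where $C$ depends only on $n$ and $s$.
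\end{proposition}

Since $f$ is convex, $-u_{ee}$ is a subsolution of the linearized equation. We combine this with a dual form of \eqref{Eq:Stability}, of Birman--Schwinger type, in which only positive kernels appear. The double integral is the interaction between the positive and the negative part of the test function. The use of such an interaction goes back to E.~Cinti, J.~Serra, and E.~Valdinoci \cite{CintiSerraValdinoci} and appears also in \cite{Xiao}, in both cases for first derivatives.

To exploit it for second derivatives, we observe that a function whose pure second derivatives do not change sign in a ball is Lipschitz there; Lemma~\ref{Lemma:Signs} is a quantitative version. Hence a singularity requires sign changes at infinitely many scales, and \eqref{Eq:Hessian} counts the balls where they occur. This gives (i). The same lemma allows us to absorb the error terms in the proof of \eqref{Eq:Hessian} itself.

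The second estimate says that, near a plane of codimension $j$, a stable solution behaves on average like a radial one in $\R^j$. We write $x=(x',x'')\in\R^j\times\R^{n-j}$.

\begin{proposition}
\label{Prop:Tube}
Let $n$, $s$, $f$, $u$ be as in Theorem~\ref{Th:Sobolev}. Let $3\leq j\leq n$ and
\begin{equation}
\label{Eq:Alpha}
0<\alpha<\min\Big\{2s,\ 1+s+\sqrt{j-1}-\frac j2\Big\}.
\end{equation}
Then
\[
\int_{B_{1/2}}\frac{f(u)}{|x'|^{j-2s+\alpha}}\d x\leq C\norm{u}_{L^1_s},
\]
where $C$ depends only on $n$, $s$, $j$, and $\alpha$.
\end{proposition}

Such an $\alpha$ exists exactly when $j<k_s$. The proof has the two steps of the radial argument of \cite{CabreCapella,CapellaEtAl,SanzPerela}: a weighted bound for a derivative of the extension, followed by an integration by parts. In place of the radial derivative we use the corrected radial derivative introduced by Xiao \cite{Xiao}, taken here in the variables $x'$ only.

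\begin{remark}
For $s=1$, stable solutions are bounded up to dimension $9$. This is due to Cabr\'e and Capella \cite{CabreCapella} in the radial case and to Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} for nonnegative $f$ in general. Brezis \cite{Brezis} asked what can be said about the blow-up set in higher dimensions. K.~Wang \cite{Wang} obtained the bound $n-10$ for the exponential. A.~Figalli and F.~Franceschini \cite{FigalliFranceschini} proved an $\varepsilon$-regularity theorem for convex $f$ and the bound $n-2q_f$. The exponent $q_f$ used in \cite{PengZou} is theirs.
\end{remark}

The plan of the paper is the following. Section~\ref{Sec:Linear} contains the linear tools and two reformulations of stability. Section~\ref{Sec:Preliminary} deals with functions whose Hessian is a measure. We prove Proposition~\ref{Prop:Hessian} and Theorem~\ref{Th:Sobolev} in Section~\ref{Sec:Hessian}, Proposition~\ref{Prop:Tube} in Section~\ref{Sec:Weighted}, and Theorems~\ref{Th:Main} and \ref{Th:Extremal} in Section~\ref{Sec:MainProof}. Appendix~\ref{Sec:Example} shows that $\tau=1/2$ is not allowed in Theorem~\ref{Th:Sobolev}.

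\section{The extension problem and the Riesz potential}
\label{Sec:Linear}

Throughout the paper $n\geq4$ and $h=f(u)$. Unless otherwise indicated, constants depend only on $n$, $s$, and the exponents in the statement being proved.

If $u$ is a stable solution in $B_r(z)$ and $c\in\R$, then $u(z+r\,\cdot)-c$ is a stable solution in $B_1$ for the nonlinearity $r^{2s}f(\cdot+c)$, which again satisfies \eqref{Eq:Hypf}. Moreover,
\begin{equation}
\label{Eq:Scaling}
\norm{u(z+r\,\cdot)}_{L^1_s}\leq Cr^{-n}\norm{u}_{L^1_s}\qquad\text{for }|z|\leq1,\ 0<r\leq1.
\end{equation}
By covering, the radii of the balls in our estimates are therefore immaterial. Note also that, for a fixed $\zeta\in C^\infty_c(\Omega)$,
\begin{equation}
\label{Eq:Pairing}
\Big|\int h\zeta\d x\Big|=\Big|\int u\,\fl\zeta\d x\Big|\leq C_\zeta\norm{u}_{L^1_s}.
\end{equation}
Since $h\geq0$, this bounds $h$ in $L^1_{\rm loc}$.

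Let $a=1-2s$. The $s$-harmonic extension $v(x,y)$ of $u$, defined for $y>0$ by the Poisson formula of Caffarelli and Silvestre \cite{CaffarelliSilvestre}, satisfies
\begin{equation}
\label{Eq:Extension}
\div(y^a\nabla v)=0\quad\text{in }\R^{n+1}_+,\qquad-d_s\lim_{y\downarrow0}y^av_y=\fl u,
\end{equation}
for a constant $d_s>0$. The extension minimizes the weighted Dirichlet integral, and thus \eqref{Eq:Stability} gives
\begin{equation}
\label{Eq:StabilityExtension}
\int_\Omega f'(u)\,\xi(x,0)^2\d x\leq d_s\int_{\R^{n+1}_+}y^a|\nabla\xi|^2\d x\d y
\end{equation}
for all $\xi\in H^1(\R^{n+1}_+,y^a)$ whose trace has compact support in $\Omega$; see \cite[Section~2]{SanzPerela}.

We denote by $K(x)=c|x|^{2s-n}$ the fundamental solution of $\fl$. The next lemma is the dual form of stability.

\begin{lemma}
\label{Lemma:Dual}
Let $u$ be a classical stable solution in $B_L$, with $L\geq4$. Let $\phi$ and $w$ be bounded nonnegative functions which vanish outside $B_1$ and satisfy $\phi^2\leq f'(u)w$ in $B_1$. Then
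\[
\iint K(x-z)\phi(x)\phi(z)\d x\d z\leq\int w\d x+CL^{2s-n}\Big(\int\phi\d x\Big)^2.
\]
\end{lemma}

\begin{proof}
Let $\xi$ solve $\fl\xi=\phi$ in $B_{L/2}$, with $\xi=0$ outside $B_{L/2}$. By the Cauchy--Schwarz inequality and \eqref{Eq:Stability},
\[
[\xi]_{H^s}^2=\int\phi\xi\leq\Big(\int w\Big)^{1/2}\Big(\int f'(u)\xi^2\Big)^{1/2}\leq\Big(\int w\Big)^{1/2}[\xi]_{H^s}.
\]
Hence $\int\phi\xi\leq\int w$. The function $K*\phi-\xi$ is $s$-harmonic in $B_{L/2}$ and is at most $CL^{2s-n}\int\phi$ outside this ball. By the maximum principle the same bound holds inside, and the lemma follows.
\end{proof}

We will truncate $K$, in the spirit of \cite{Silvestre}. Fix a smooth positive radial function $K^1\leq K$ with $K^1=K$ outside $B_1$ and $K^1\leq K/2$ in $B_{1/2}$. For $0<R\leq1$ set
\[
K^R(x)=R^{2s-n}K^1(x/R),\qquad K_R=K-K^R.
\]
Then $K_R$ vanishes outside $B_R$. Since $K^R(x)\geq c(R+|x|)^{2s-n}$, there is $c_0>0$, independent of $R$, such that
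\begin{equation}
\label{Eq:Kernels}
0\leq K_R\leq K,\qquad K_R\geq K/2\ \text{ in }B_{R/2},\qquad K^R\geq c_0\ \text{ in }B_2.
\end{equation}

\begin{lemma}
\label{Lemma:Truncation}
Let $u\in L^1_s$ solve $\fl u=h$ in $B_4$, with $h\in L^1_{\rm loc}(B_4)$, and let $0<R\leq1$. Then $u-K_R*h$ is smooth in $B_2$ and, for every $i\geq0$,
\[
|D^i(u-K_R*h)|\leq C_iR^{-n-i}\norm{u}_{L^1_s}\quad\text{in }B_2.
\]
Moreover, $|\widehat{K_1}(\xi)|\leq C(1+|\xi|)^{-2s}$.
\end{lemma}

\begin{proof}
The function $J=\fl K^1$ is smooth, and outside $B_2$ it equals $c_{n,s}K_1*|\cdot|^{-n-2s}$. Thus $|D^iJ|\leq C_i(1+|x|)^{-n-2s}$. With $J_R=R^{-n}J(\cdot/R)$ we have $\fl K_R=\delta_0-J_R$. Testing the equation with $K_R*\zeta$, for $\zeta\in C^\infty_c(B_2)$, we find $u=K_R*h+J_R*u$ in $B_2$. This gives the first estimate. The second one holds because $K_1$ and $J$ are integrable and $|\xi|^{2s}\widehat{K_1}=1-\widehat J$.
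\end{proof}

Finally, we measure the oscillation of $u$ and the mass of $h$ at scale $r$ by
\[
Y(z,r)=\inf_{c\in\R}\norm{u(z+r\,\cdot)-c}_{L^1_s},\qquad M(z,r)=r^{2s-n}\int_{B_{r/2}(z)}h\d x.
\]
Let $(u)_{z,r}$ be the mean of $u$ in $B_r(z)$. Comparing the weights, we see that
\begin{equation}
\label{Eq:Comparable}
Y(z',r')+|(u)_{z',r'}-(u)_{z,r}|\leq C_A\,Y(z,r)
\end{equation}
whenever $|z-z'|\leq Ar$ and $r/A\leq r'\leq Ar$.

\begin{lemma}
\label{Lemma:Decay}
There is $\theta\in(0,1)$, depending only on $n$ and $s$, with the following property. If $u\in L^1_s$ solves $\fl u=h$ in $B_r(z)$ and $0\leq h\in L^1_{\rm loc}$, then
\[
Y(z,\theta r)\leq\theta^sY(z,r)+CM(z,r).
\]
Consequently, for every $N\geq1$,
\begin{equation}
\label{Eq:DecayIterated}
Y(z,\theta^Nr)\leq\theta^{Ns}Y(z,r)+C\sum_{l=0}^{N-1}\theta^{(N-l)s}M(z,\theta^lr).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $z=0$, $r=1$, and $Y(0,1)=\norm{u}_{L^1_s}$. Write $u=u_0+u_1$ with $u_1=K*(h\chi_{B_{1/2}})$, so that $\norm{u_1}_{L^1_s}\leq CM(0,1)$. Since $u_0$ is $s$-harmonic in $B_{1/2}$, we have $\norm{u_0}_{C^1(B_{1/4})}\leq C\norm{u_0}_{L^1_s}$. Fix $\kappa$ with $s<\kappa<\min\{2s,1\}$. For $|x|\leq1/(4\theta)$,
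\[
|u_0(\theta x)-u_0(0)|\leq C(\theta|x|)^\kappa\norm{u_0}_{L^1_s}.
\]
The remaining points contribute at most $C\theta^{2s}\norm{u_0}_{L^1_s}$ to the $L^1_s$ norm of $u_0(\theta\,\cdot)-u_0(0)$. Using \eqref{Eq:Scaling} for $u_1$, we get
\[
Y(0,\theta)\leq C\theta^\kappa Y(0,1)+C\theta^{-n}M(0,1).
\]
It remains to choose $\theta$ with $C\theta^\kappa\leq\theta^s$.
\end{proof}

\section{Preliminary results: functions whose Hessian is a measure}
\label{Sec:Preliminary}

No equation is used in this section. Let $\cE$ be the finite set formed by the coordinate vectors $e_i$ and the vectors $(e_i+e_l)/\sqrt2$, $i<l$. Given an integrable function $w$ whose Hessian is a measure, and a ball $B$, we define
\[
\mu=\sum_{e\in\cE}|w_{ee}|,\qquad\nu(B)=\sum_{e\in\cE}\min\big\{(w_{ee})_+(B),\,(w_{ee})_-(B)\big\},
\]
and
\[
\pi=\sum_{e\in\cE}(w_{ee})_+\otimes(w_{ee})_-,\qquad\cG(B)=\int_{B\times B}|x-z|^{2s-n}\d\pi(x,z).
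\]
The measure $\mu$ is comparable to $|D^2w|$. The quantity $\nu(B)$ is nondecreasing in $B$ and measures how much the second derivatives change sign in $B$. Clearly,
\begin{equation}
\label{Eq:NuPi}
\nu(B)^2\leq C\pi(B\times B).
\end{equation}

The first lemma says that, in the absence of sign changes, $\mu$ cannot be more concentrated than a measure on a hyperplane.

\begin{lemma}
\label{Lemma:Signs}
There is a constant $C_0$, depending only on $n$, such that for every $\Lambda\geq24\sqrt n$,
\[
\mu(B_r(x))\leq C_0\Lambda^{1-n}\mu(B_{\Lambda r}(x))+C_0\Lambda\,\nu(B_{\Lambda r}(x)).
\]
\end{lemma}

\begin{proof}
Assume $x=0$ and $r=1$, and write $\nu=\nu(B_\Lambda)$. By the Poincar\'e inequality, after subtracting an affine function we have $\norm{w}_{L^1(B_\Lambda)}\leq C\Lambda^2\mu(B_\Lambda)$.

Take a radial $\zeta\in C^\infty_c(B_3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_2$, and let $\tilde w=\zeta*w$. For each $i$, one of the measures $(w_{x_ix_i})_\pm$ has mass at most $\nu$ in $B_\Lambda$. Hence there are signs $\epsilon_i\in\{-1,1\}$ with $\epsilon_i\tilde w_{x_ix_i}\geq-\nu$ in $B_{\Lambda/2}$. The function
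\[
W=\tilde w+\frac\nu2\sum_{i=1}^n\epsilon_ix_i^2
\]
is then convex or concave in each variable separately in $B_{\Lambda/2}$.

A convex or concave function $\varphi$ on $(-\ell,\ell)$ satisfies
\[
\sup_{(-\ell/2,\ell/2)}|\varphi|\leq\frac C\ell\int_{-\ell}^\ell|\varphi|,\qquad\sup_{(-\ell/4,\ell/4)}|\varphi'|\leq\frac C\ell\sup_{(-\ell/2,\ell/2)}|\varphi|.
\]
Let $\ell=\Lambda/(2\sqrt n)\geq12$. We apply the first inequality to $W$ successively in each variable, and then the second one. This gives
\[
\sup_{B_3}|\nabla W|\leq C\Lambda^{-n-1}\int_{(-\ell,\ell)^n}|W|\d x,
\]
and therefore
\begin{equation}
\label{Eq:Lipschitz}
\sup_{B_3}|\nabla\tilde w|\leq C\Lambda^{1-n}\mu(B_\Lambda)+C\Lambda\nu.
\end{equation}

The function $\zeta*\zeta$ is nonnegative, bounded, supported in $B_6$, and at least $|B_1|$ in $B_1$. Thus, for $e\in\cE$,
\begin{align*}
|B_1|\,|w_{ee}|(B_1)&\leq\int\zeta*\zeta\d|w_{ee}|\leq\Big|\int\zeta*\zeta\d w_{ee}\Big|+C\nu\\
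&=\Big|\int\zeta_e\tilde w_e\d x\Big|+C\nu.
\end{align*}
We conclude by \eqref{Eq:Lipschitz}.
\end{proof}

Integrating this inequality against $\mu$, we bound the Riesz energies of $\mu$ by the interaction $\cG$.

\begin{lemma}
\label{Lemma:Energy}
Let $1/2<\tau\leq1$ and $\tau\geq s$. Then
\[
\int_{B_{1/2}}\int_{B_{1/2}}|x-z|^{2\tau-n}\d\mu(x)\d\mu(z)\leq C\big(\cG(B_1)+\mu(B_1)^2\big).
\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. For a large $\Lambda$ to be chosen, let $r_i=\Lambda^{-i}/8$ and $D_i=B_{1/2+r_i}$, and set
\[
A_i=\int_{D_i}\mu(B_{r_i}(x))\d\mu(x),\qquad P_i=\pi\big(\{(x,z)\in B_1\times B_1:|x-z|<r_i\}\big).
\]
Lemma~\ref{Lemma:Signs}, with $\Lambda/4$ in place of $\Lambda$, gives
\[
A_{i+1}\leq C\Lambda^{1-n}A_i+C\Lambda\int_{D_{i+1}}\nu(B_{r_i/4}(x))\d\mu(x).
\]
Cover $D_{i+1}$ by balls $B^l$ of radius $r_i/4$, centered in $D_{i+1}$, whose doubles $2B^l$ have bounded overlap. The last integral is at most $\sum_l\mu(B^l)\nu(2B^l)$. Since $B^l\subset D_i$, we have $\sum_l\mu(B^l)^2\leq CA_i$, while $\sum_l\nu(2B^l)^2\leq CP_i$ by \eqref{Eq:NuPi}. Young's inequality now yields
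\[
A_{i+1}\leq C\Lambda^{1-n}A_i+C_\Lambda P_i,
\]
with $C$ independent of $\Lambda$. Hence
\[
r_{i+1}^{2\tau-n}A_{i+1}\leq C\Lambda^{1-2\tau}\,r_i^{2\tau-n}A_i+C_\Lambda\,r_i^{2\tau-n}P_i.
\]
As $\tau>1/2$, we can fix $\Lambda$ with $C\Lambda^{1-2\tau}\leq1/2$. Summing in $i$ and using $\tau\geq s$,
\[
\sum_ir_i^{2\tau-n}A_i\leq CA_0+C\sum_ir_i^{2s-n}P_i\leq C\mu(B_1)^2+C\cG(B_1).
\]
The sum on the left controls the pairs with $|x-z|<r_0$. The other pairs contribute at most $C\mu(B_1)^2$.
\end{proof}

\section{Second derivatives of the nonlinearity. Proof of Proposition~\ref{Prop:Hessian}}
\label{Sec:Hessian}

We use the notation of Section~\ref{Sec:Preliminary} with $w=h=f(u)$. Here $h$ is $C^2$, and we identify $\mu$ with its density. The error terms will be measured by
\[
\cI(B)=\int_B\int_B|x-z|^{2+2s-n}\mu(x)\mu(z)\d x\d z.
\]
Since $n\geq4$, this is a Riesz kernel, which is positive definite. Hence $\cI^{1/2}$ is subadditive under coverings. Also, $\mu(B)^2\leq C\cI(B)$ for $B\subset B_2$.

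\begin{proof}[Proof of Proposition~\ref{Prop:Hessian}]
Write $Y=\norm{u}_{L^1_s}$. In the first two steps we assume that $u$ is a classical stable solution in $B_L$, where $L\geq4$ is fixed so that the factor $CL^{2s-n}$ in Lemma~\ref{Lemma:Dual} is at most $c_0/2$.

\textbf{Step 1.} We claim that, for $\eta\in C^\infty_c(B_1)$ with $0\leq\eta\leq1$, and for $0<R\leq1$,
\begin{multline}
\label{Eq:Basic}
\Big(\int\eta\mu\d x\Big)^2+\int K_R(x-z)\,\eta(z)^2\d\pi(x,z)\\
\leq C\iint K_R(x-z)\big(\eta(x)-\eta(z)\big)^2\mu(x)\mu(z)\d x\d z+C_{\eta,R}Y^2,
\end{multline}
where the first constant does not depend on $\eta$ or $R$.

Fix $e\in\cE$, and let $p=(h_{ee})_-$ and $q=(h_{ee})_+$. By convexity,
\[
h_{ee}=f'(u)u_{ee}+f''(u)u_e^2\geq f'(u)u_{ee}.
\]
Thus $p\leq-f'(u)u_{ee}$ wherever $p>0$ and, since $f'\geq0$, we have $u_{ee}<0$ at those points. Lemma~\ref{Lemma:Dual} therefore applies to $\phi=\eta p$ and $w=-\eta^2p\,u_{ee}$. By Lemma~\ref{Lemma:Truncation},
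\[
-u_{ee}\leq K_R*p-K_R*q+CR^{-n-2}Y\quad\text{in }B_1.
\]
With $\Theta=\int\eta p$, we obtain
\[
\int\eta p\,K*(\eta p)+\int\eta^2p\,K_R*q\leq\int\eta^2p\,K_R*p+CR^{-n-2}Y\Theta+\frac{c_0}2\Theta^2.
\]
By symmetry,
\begin{multline*}
\int\eta^2p\,K_R*p=\int\eta p\,K_R*(\eta p)\\
+\frac12\iint K_R(x-z)\big(\eta(x)-\eta(z)\big)^2p(x)p(z)\d x\d z.
\end{multline*}
We move the first term on the right to the other side, and use that $K-K_R=K^R\geq c_0$ in $B_2$. This leaves
\begin{multline*}
\frac{c_0}2\Theta^2+\int\eta^2p\,K_R*q\\
\leq\frac12\iint K_R(x-z)\big(\eta(x)-\eta(z)\big)^2p(x)p(z)\d x\d z+CR^{-n-2}Y\Theta.
\end{multline*}
Moreover, $\int\eta q=\Theta+\int\eta_{ee}h\leq\Theta+C_\eta Y$ by \eqref{Eq:Pairing}. Young's inequality and a sum over $e\in\cE$ give \eqref{Eq:Basic}.

\textbf{Step 2.} We claim that, for every $\varepsilon>0$,
\begin{equation}
\label{Eq:Absorb}
\cI(B_{1/32})\leq\varepsilon\,\cI(B_2)+C_\varepsilon Y^2.
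\end{equation}

First use \eqref{Eq:Basic} with $R=1$ and $\eta=1$ in $B_{1/2}$. By \eqref{Eq:Kernels},
\begin{equation}
\label{Eq:GByI}
\cG(B_{1/4})\leq C\cI(B_2)+CY^2.
\end{equation}
Let $\cI_R$ be the part of $\cI(B_{1/8})$ that comes from pairs with $|x-z|\leq R$. Lemma~\ref{Lemma:Energy}, rescaled and with $\tau=1$, gives
\begin{equation}
\label{Eq:SmallScales}
\cI_R\leq R^{2s}\int_{B_{1/8}}\int_{B_{1/8}}\frac{\mu(x)\mu(z)}{|x-z|^{n-2}}\d x\d z\leq CR^{2s}\big(\cI(B_2)+Y^2\big).
\end{equation}

Now use \eqref{Eq:Basic} again, with $R\leq1/16$ and a fixed $\eta$ supported in $B_{1/16}$ and equal to $1$ in $B_{1/32}$. Its right-hand side only involves pairs in $B_{1/8}$ at distance at most $R$. Hence
\[
\mu(B_{1/32})^2\leq C\cI_R+C_RY^2\leq CR^{2s}\cI(B_2)+C_RY^2.
\]
For $R'\in(0,1)$, we split $\cI(B_{1/32})$ at $|x-z|=R'$ and apply \eqref{Eq:SmallScales} once more:
\[
\cI(B_{1/32})\leq C\big((R')^{2s}+(R')^{2+2s-n}R^{2s}\big)\cI(B_2)+C_{R,R'}Y^2.
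\]
Choosing first $R'$ and then $R$ small, we get \eqref{Eq:Absorb}.

\textbf{Step 3.} We conclude by the absorption argument of L.~Simon \cite{Simon}. Let $u$ be a classical stable solution in $B_1$. Replacing $u$ by $u(t\,\cdot)$ and letting $t\uparrow1$ at the end, we may assume that $\mu$ is bounded in $B_1$. Then
\[
Q=\sup\big\{r^{n+2+2s}\,\cI(B_r(z))\,:\,B_{2r}(z)\subset B_1\big\}
\]
is finite. If $B_{Lt}(z')\subset B_1$, we apply \eqref{Eq:Absorb} to $u(z'+t\,\cdot)$ and use \eqref{Eq:Scaling} to get
\[
t^{n+2+2s}\,\cI(B_{t/32}(z'))\leq\varepsilon\,t^{n+2+2s}\,\cI(B_{2t}(z'))+C_\varepsilon Y^2\leq\varepsilon Q+C_\varepsilon Y^2.
\]
Given $B_{2r}(z)\subset B_1$, take $t=r/L$ and cover $B_r(z)$ by a bounded number of balls $B_{t/32}(z')$ with $z'\in B_r(z)$. By subadditivity, $Q\leq C\varepsilon Q+C_\varepsilon Y^2$, with $C$ independent of $\varepsilon$. Hence $Q\leq CY^2$.

In particular $\mu(B_{1/2})\leq CY$. Together with \eqref{Eq:Pairing}, this bounds $h$ in $W^{2,1}(B_{1/2})$. In $\cG(B_{1/2})$, the pairs at small distance are controlled by \eqref{Eq:GByI}, rescaled to small balls, and the others by $\mu(B_{1/2})^2$. This proves \eqref{Eq:Hessian} for $e=e_1$, and thus, after a rotation, for every $e$.
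\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Sobolev}]
By scaling and covering, we may assume that $u$ is a stable solution in $B_{32}$. Proposition~\ref{Prop:Hessian} and Lemma~\ref{Lemma:Energy}, both rescaled, give
\[
\norm{\chi_{B_8}\Delta h}_{H^{-\tau}(\R^n)}^2\leq C\int_{B_8}\int_{B_8}|x-z|^{2\tau-n}\mu(x)\mu(z)\d x\d z\leq C\norm{u}_{L^1_s}^2.
\]
By interior regularity for the Laplacian and \eqref{Eq:Pairing}, $\norm{h}_{H^{2-\tau}(B_4)}\leq C\norm{u}_{L^1_s}$. The estimate for $u$ follows from Lemma~\ref{Lemma:Truncation} with $R=1$.
\end{proof}

\section{Weighted integrability. Proof of Proposition~\ref{Prop:Tube}}
\label{Sec:Weighted}

Fix $3\leq j\leq n$ and let $\rho=|x'|$. Let $\cN$ be the Dirichlet-to-Neumann operator of the unit ball of $\R^j$. It multiplies spherical harmonics of degree $\ell$ by $\ell$, and $e^{-t\cN}$ is the Poisson integral at radius $e^{-t}$, whose kernel is symmetric, positive, and of mass one. For $\varphi\in C^2(\Sph^{j-1})$ it follows that
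\begin{equation}
\label{Eq:N}
\int_{\Sph^{j-1}}\cN\varphi=0,\qquad\int_{\Sph^{j-1}}\varphi_+\,\cN\varphi\geq0,\qquad\norm{\cN\varphi}_{L^2}\leq\norm{\nabla_{\Sph^{j-1}}\varphi}_{L^2}.
\end{equation}
Since $f$ lies above its tangent lines, we also have $\cN f(\varphi)\leq f'(\varphi)\cN\varphi$.

Following \cite{Xiao}, we set
\[
T=\frac1\rho\,\cN-\partial_\rho,
\]
where $\cN$ now acts on the angular part of $x'$, with the other variables frozen. Then
\begin{equation}
\label{Eq:Convexity}
Th\leq f'(u)\,Tu.
\end{equation}
On harmonics of degree $\ell$, the Laplacian in $x'$ is
\[
\Delta_\ell=\partial_\rho^2+\frac{j-1}{\rho}\partial_\rho-\frac{\ell(\ell+j-2)}{\rho^2},
\]
and a direct computation shows that $(\ell/\rho-\partial_\rho)\Delta_\ell=\Delta_{\ell+1}(\ell/\rho-\partial_\rho)$. Hence, if $v$ is the $s$-harmonic extension of $u$, the function $g=Tv$ solves
\begin{equation}
\label{Eq:g}
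\div(y^a\nabla g)=y^a\,\frac{(2\cN+j-1)g}{\rho^2}\quad\text{in }\{y>0,\ \rho>0\}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{Prop:Tube}]
Away from $\{x'=0\}$ the estimate follows from \eqref{Eq:Pairing}. Covering the rest by small balls centered on this plane, we may assume that $u$ is a stable solution in $B_8$. Write $Y=\norm{u}_{L^1_s}$, and let $B_1^+$ be the upper unit half-ball of $\R^{n+1}$. Integrals with the weight $y^a$ are taken over $B_1^+$.

Split $u=\chi u+(1-\chi)u$, with $\chi\in C^\infty_c(B_3)$ equal to $1$ in $B_2$. By Theorem~\ref{Th:Sobolev}, $\norm{\chi u}_{H^{1+2s}}\leq CY$. The extension of $(1-\chi)u$ is estimated in $B_1^+$ by differentiating the Poisson formula. Using \eqref{Eq:N}, we get
\begin{equation}
\label{Eq:EnergyExtension}
\int y^ag^2\leq C\int y^a|\nabla_xv|^2\leq CY^2.
\end{equation}
The same splitting shows that $\nabla_xv\in H^1(B_1^+,y^a)$ and that $-d_sy^av_y\to h$ in $H^1(B_1)$ as $y\downarrow0$. Therefore, away from $\{\rho=0\}$, we have $g\in H^1(y^a)$ and $-d_sy^ag_y\to Th$ in $L^2$. This justifies the integrations by parts below.

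By \eqref{Eq:Alpha} we can fix $\gamma$ with
\begin{equation}
\label{Eq:Gamma}
\max\Big\{1,\ \frac j2-1-s+\alpha\Big\}<\gamma<\sqrt{j-1}.
\end{equation}
We also set $\delta=(1-|x|^2-y^2)_+$ and $b=n+3$.

\textbf{Step 1.} We claim that
\begin{equation}
\label{Eq:WeightedDirichlet}
\int y^ag_+^2\,\rho^{-2\gamma-2}\delta^{2b}\leq CY^2.
\end{equation}

Let $\eta=\eta(\rho,x'',y)$ be Lipschitz and vanish outside $B_1^+$ and near $\{\rho=0\}$. Multiplying \eqref{Eq:g} by $g_+\eta^2$, and using \eqref{Eq:N} and \eqref{Eq:Convexity}, we find
\[
d_s\int y^a\nabla g\cdot\nabla(g_+\eta^2)+d_s(j-1)\int y^a\frac{g_+^2\eta^2}{\rho^2}\leq\int_{\{y=0\}}f'(u)g_+^2\eta^2\d x.
\]
By \eqref{Eq:StabilityExtension} with $\xi=g_+\eta$, the right-hand side is at most
\[
d_s\int y^a\nabla g\cdot\nabla(g_+\eta^2)+d_s\int y^ag_+^2|\nabla\eta|^2.
\]
Hence
\begin{equation}
\label{Eq:Hardy}
(j-1)\int y^a\frac{g_+^2\eta^2}{\rho^2}\leq\int y^ag_+^2|\nabla\eta|^2.
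\end{equation}

Take $\eta=\omega\delta^b$, with $\omega=\min\{\rho^{-\gamma},\varepsilon^{-2\gamma}\rho^\gamma\}$. Since $\gamma>1$, the quotient $\eta/\rho$ is bounded. By \eqref{Eq:EnergyExtension}, an additional cut-off at $\{\rho=0\}$ can then be removed, and both sides of \eqref{Eq:Hardy} are finite. As $|\omega'|=\gamma\omega/\rho$ and $\gamma^2<j-1$, Young's inequality gives
\[
\int y^a\frac{g_+^2\eta^2}{\rho^2}\leq C\int y^ag_+^2\,\omega^2\delta^{2b-2}.
\]
For a small $c>0$, the part of the right-hand side where $\rho\leq c\delta$ is absorbed by the left-hand side. Where $\rho>c\delta$ we have $\omega^2\delta^{2b-2}\leq C$, and we use \eqref{Eq:EnergyExtension}. Letting $\varepsilon\to0$, we obtain \eqref{Eq:WeightedDirichlet}.

\textbf{Step 2.} Let $p=j-2s+\alpha$, so that $0<p<j$. Define
\[
Z=\rho^2+y^2+\varepsilon^2,\qquad\Psi=Z^{-p/2}\delta^b.
\]
For $i\leq j$ we have $\div(y^a\nabla(x_i\Psi))=y^ax_i\,\cL\Psi$, where
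\[
\cL=\partial_\rho^2+\frac{j+1}\rho\partial_\rho+\Delta_{x''}+\partial_y^2+\frac ay\partial_y.
\]
We differentiate \eqref{Eq:Extension} in $x_i$, test with $x_i\Psi$, and sum over $i\leq j$. Since $\Psi$ is $C^2$ and even in $y$, its conormal derivative vanishes, and we get
\begin{equation}
\label{Eq:Parts}
\int_{\{y=0\}}h\,(j\Psi+\rho\Psi_\rho)\d x=d_s\int y^a\rho\,v_\rho\,\cL\Psi=d_s\int y^a\rho\,g\,(-\cL\Psi).
\end{equation}
In the last equality we used that $\cN v$ has zero mean on spheres.

On the left-hand side,
\[
j\Psi+\rho\Psi_\rho\geq(j-p)\Psi-2b\rho^2Z^{-p/2}\delta^{b-1}\geq\frac{j-p}2\Psi-C.
\]
Indeed, the negative term is at most $(j-p)\Psi/2$ where $\rho^2\leq c\delta$, and it is bounded elsewhere.

For the right-hand side we compute
\[
-\cL Z^{-p/2}=pZ^{-p/2-1}\Big(j+4-2s-(p+2)\frac{\rho^2+y^2}{Z}\Big).
\]
The last factor is bounded, and it is at least $2-\alpha>0$. Moreover,
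\[
\big|\cL\Psi-\delta^b\cL Z^{-p/2}\big|\leq CZ^{-p/2}\delta^{b-2}.
\]
Hence $0\leq-\cL\Psi\leq CZ^{-p/2-1}\delta^b$ where $Z\leq c\delta^2$. Where $Z>c\delta^2$ we have $|\cL\Psi|\leq C$, because $b\geq p+2$.

Inserting these bounds in \eqref{Eq:Parts}, and using $h\geq0$, \eqref{Eq:Pairing}, and \eqref{Eq:EnergyExtension}, we arrive at
\[
\int_{\{y=0\}}h\Psi\d x\leq CY+C\int y^a\rho\,g_+\delta^b(\rho^2+y^2)^{-p/2-1}.
\]
By the Cauchy--Schwarz inequality and \eqref{Eq:WeightedDirichlet}, the last integral is at most
\[
CY\Big(\int y^a\rho^{2\gamma+4}(\rho^2+y^2)^{-p-2}\Big)^{1/2}\leq CY\Big(\int_0^1t^{2\gamma-2p+j+a}\d t\Big)^{1/2}.
\]
This is finite because $\gamma>j/2-1-s+\alpha$. We let $\varepsilon\to0$ to finish the proof.
\end{proof}

\section{Proof of the main theorem}
\label{Sec:MainProof}

In this section $u$ is a limit stable solution of \eqref{Eq:Main}, $h=f(u)$, and $\theta$ is the constant of Lemma~\ref{Lemma:Decay}. We first pass our estimates to the limit.

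\begin{lemma}
\label{Lemma:Limit}
The function $u$ solves \eqref{Eq:Main} in the sense of distributions. The Hessian of $h$ is a locally finite measure, and $\cG(B)<\infty$ for every ball $B\Subset\Omega$. If $B_r(z)\Subset\Omega$ and $E\subset B_{r/2}(z)$ is measurable, then
\begin{equation}
\label{Eq:Equi}
r^{2s-n}\int_Eh\d x\leq C\big(r^{-n}|E|\big)^{1/n}\,Y(z,r).
\end{equation}
If, in addition, $P$ is a plane of codimension $j\geq3$ through $z$ and $\alpha$ satisfies \eqref{Eq:Alpha}, then
\begin{equation}
\label{Eq:TubeScaled}
\int_{B_{r/2}(z)}\frac{h}{\dist(x,P)^{j-2s+\alpha}}\d x\leq Cr^{n-j-\alpha}\,Y(z,r).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_k$ be the approximating solutions in a slightly larger ball, and let $h_k=\lambda_kf(u_k)$. By Proposition~\ref{Prop:Hessian}, the functions $h_k$ are bounded in $W^{2,1}_{\rm loc}$. Along a subsequence they converge to $h$ almost everywhere and in $L^1_{\rm loc}$. Thus $u$ solves the equation and $D^2h$ is a measure.

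Along a further subsequence, $((h_k)_{ee})_\pm$ converge weakly to measures which dominate $(h_{ee})_\pm$. The kernel $|x-z|^{2s-n}$ is nonnegative and lower semicontinuous, so \eqref{Eq:Hessian} and a covering give $\cG(B)<\infty$.

Finally, we apply Propositions~\ref{Prop:Hessian} and \ref{Prop:Tube} to $u_k(z+r\,\cdot)-c$, let $k\to\infty$, and minimize in $c$. The second one gives \eqref{Eq:TubeScaled}. The first one gives \eqref{Eq:Equi}, by the embedding $W^{1,1}\subset L^{n/(n-1)}$ and H\"older's inequality.
\end{proof}

Next we need a regularity criterion at a single point. Criteria of this type are proved in \cite{FigalliFranceschini,PengZou}. With \eqref{Eq:Equi} at hand, the one we need has a short proof.

\begin{lemma}
\label{Lemma:Epsilon}
If $x_0\in\Omega$ and $\sum_iY(x_0,\theta^i)<\infty$, then $x_0\notin\Sigma(u)$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Comparable}, $Y(x_0,r)\to0$ and $(u)_{x_0,r}$ converges to some $t_0\in\R$ as $r\to0$.

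Suppose that $B_r(z)\Subset\Omega$ and $(u)_{z,r}\leq t_0+1$. The set $E=B_{r/2}(z)\cap\{u>t_0+2\}$ satisfies $r^{-n}|E|\leq CY(z,r)$, and $h\leq f(t_0+2)$ in the rest of $B_{r/2}(z)$. Hence \eqref{Eq:Equi} and Lemma~\ref{Lemma:Decay} give
\[
Y(z,\theta r)\leq\big(\theta^s+CY(z,r)^{1/n}\big)Y(z,r)+Cf(t_0+2)\,r^{2s}.
\]
Fix $\varepsilon_0>0$ with $\theta^s+C\varepsilon_0^{1/n}<1$.

Let $r$ be small, $z\in B_r(x_0)$, and $Y_i=Y(z,\theta^ir)$. Assume that
\begin{equation}
\label{Eq:Induction}
Y_i\leq\varepsilon_0\quad\text{and}\quad|(u)_{z,\theta^ir}-t_0|\leq1
\end{equation}
for all $i<N$. Summing the previous inequality and using \eqref{Eq:Comparable}, we get
\[
\sum_{i=0}^NY_i+|(u)_{z,\theta^Nr}-(u)_{x_0,r}|\leq C\big(Y(x_0,r)+f(t_0+2)\,r^{2s}\big),
\]
with $C$ independent of $N$, $z$, and $r$. If $r$ is small enough, this yields \eqref{Eq:Induction} for $i=N$. By induction, \eqref{Eq:Induction} holds for all $i$, and so $|u-t_0|\leq1$ at every Lebesgue point in $B_r(x_0)$.
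\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Main}]
\textbf{Step 1.} We prove (i). Fix a ball $B\Subset\Omega$ and $\varepsilon\in(0,s)$, and let $\beta=n-2-2s+\varepsilon$. Since $\beta<n-1$, we can choose $\Lambda$ in Lemma~\ref{Lemma:Signs} with $C_0\Lambda^{1-n}\leq\Lambda^{-\beta}/2$. For large $i$, set $r_i=\Lambda^{-i}$ and
\[
E_i=\{x\in B\,:\,\nu(B_{r_i}(x))>r_i^\beta\}.
\]
Take a maximal family of disjoint balls of radius $r_i$ centered in $E_i$, and let $N_i$ be its cardinality. The concentric balls of radius $2r_i$ cover $E_i$. Let $B'\Subset\Omega$ be a ball slightly larger than $B$. By \eqref{Eq:NuPi},
\[
N_ir_i^{2\beta}\leq C\pi\big(\{(x,z)\in B'\times B':|x-z|<2r_i\}\big).
\]
We multiply by $r_i^{2s-n}$ and sum. By Lemma~\ref{Lemma:Limit},
\[
\sum_iN_i\,r_i^{\,n-4-2s+2\varepsilon}\leq C\cG(B')<\infty.
\]
Therefore the set $E$ of points that belong to infinitely many $E_i$ has dimension at most $n-4-2s+2\varepsilon$. It is empty if this number is negative.

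Let $x\in B\setminus E$; constants may now depend on $x$ and $u$. For large $i$, Lemma~\ref{Lemma:Signs} gives
\[
r_{i+1}^{-\beta}\mu(B_{r_{i+1}}(x))\leq\tfrac12\,r_i^{-\beta}\mu(B_{r_i}(x))+C_0\Lambda^{1+\beta}.
\]
Hence $\mu(B_r(x))\leq Cr^\beta$ for small $r$. By the Poincar\'e inequality, there are affine functions $\ell_r$ with
\[
r^{-n}\int_{B_r(x)}|h-\ell_r|\leq Cr^{2-n}\mu(B_r(x))\leq Cr^{\varepsilon-2s}.
\]
Then $|\ell_r-\ell_{2r}|\leq Cr^{\varepsilon-2s}$ in $B_r(x)$. Since the exponent is negative, a sum over the dyadic scales above $r$ gives $|\ell_r|\leq Cr^{\varepsilon-2s}$ in $B_r(x)$. Thus $M(x,r)\leq Cr^\varepsilon$. By \eqref{Eq:DecayIterated}, $Y(x,\theta^i)\leq C\theta^{\varepsilon i}$, and Lemma~\ref{Lemma:Epsilon} shows that $x\notin\Sigma(u)$.

We have proved $\Sigma(u)\cap B\subset E$. Letting $\varepsilon\to0$, we obtain (i).

\textbf{Step 2.} We prove (ii). Let $j=n-d<k_s$. If $j\leq4$, the statement follows from (i), so we assume $j\geq5$. Since $j<k_s$, we can fix $\alpha\in(0,s)$ satisfying \eqref{Eq:Alpha}.

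Up to an $\cH^d$-null set, a countably $d$-rectifiable set is covered by countably many $C^1$ submanifolds of dimension $d$. We may therefore assume that $S$ is a $C^1$ graph with Lipschitz constant at most $1$. Fix $z_0\in S\cap\Omega$, write $S_t=S\cap B_t(z_0)$, and take $t>0$ with $B_{3t}(z_0)\Subset\Omega$. It suffices to show that $\cH^d(\Sigma(u)\cap S_t)=0$.

Let $N$ be a large integer, to be chosen. Since $S$ is $C^1$, there is $r_0\leq t/4$, depending on $N$, with the following property: for $z\in S_{2t}$ and $r\leq r_0$, the set $S\cap B_r(z)$ lies within distance $\theta^Nr$ of the tangent plane $P$ at $z$.

Let $\theta^Nr\leq\varrho\leq r$. For $z'\in S\cap B_r(z)$, the ball $B_{\varrho/2}(z')$ lies in $B_{2r}(z)$ and within distance $2\varrho$ of $P$. By Fubini's theorem and \eqref{Eq:TubeScaled},
\begin{align*}
\int_{S\cap B_r(z)}M(\cdot,\varrho)\d\cH^d&\leq C\varrho^{2s-j}\int_{B_{2r}(z)\cap\{\dist(x,P)<2\varrho\}}h\d x\\
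&\leq C\Big(\frac\varrho r\Big)^\alpha r^d\,Y(z,4r)\leq C\Big(\frac\varrho r\Big)^\alpha\int_{S\cap B_r(z)}Y(\cdot,r)\d\cH^d.
\end{align*}
The last inequality follows from \eqref{Eq:Comparable}. We use this with $\varrho=\theta^lr$ in \eqref{Eq:DecayIterated}. Since $\alpha<s$,
\[
\int_{S\cap B_r(z)}Y(\cdot,\theta^Nr)\d\cH^d\leq C\theta^{N\alpha}\int_{S\cap B_r(z)}Y(\cdot,r)\d\cH^d,
\]
with $C$ independent of $N$. For $t'\leq2t$, we cover $S_{t'}$ by such balls, with bounded overlap. If $N$ is large enough, we obtain
\[
\int_{S_{t'}}Y(\cdot,\theta^Nr)\d\cH^d\leq\frac12\int_{S_{t'+r}}Y(\cdot,r)\d\cH^d\qquad\text{for all }r\leq r_0.
\]

We may assume $\theta^N\leq1/2$, so that the radii $r_i=\theta^{Ni}r_0$ have sum less than $t$. Iterating,
\[
\int_{S_t}Y(\cdot,r_i)\d\cH^d\leq2^{-i}\int_{S_{2t}}Y(\cdot,r_0)\d\cH^d.
\]
Thus $\sum_iY(z,r_i)<\infty$ for $\cH^d$-almost every $z\in S_t$. By \eqref{Eq:Comparable} and Lemma~\ref{Lemma:Epsilon}, these points are not in $\Sigma(u)$.
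\end{proof}

The result for the extremal solution is a particular case.

\begin{proof}[Proof of Theorem~\ref{Th:Extremal}]
For $\lambda<\lambda^*$, the minimal solution $u_\lambda$ is bounded and stable \cite{RosOtonSerra}. Since $f\in C^2$, interior regularity gives $u_\lambda\in C^2(\Omega)$. Moreover, $u_\lambda\to u^*$ in $L^1(\R^n)$. Hence $u^*$ is a limit stable solution for the nonlinearity $\lambda^*f$, and Theorem~\ref{Th:Main} applies.
\end{proof}

\appendix

\section{Optimality of the Sobolev exponent}
\label{Sec:Example}

\begin{proposition}
For every $s\in(0,1)$, neither of the two bounds in Theorem~\ref{Th:Sobolev} holds with $\tau=1/2$.
\end{proposition}

\begin{proof}
Let $\phi\in C^\infty_c(B_4\setminus\overline{B_3})$ be nontrivial, odd in $x_1$, and nonnegative for $x_1>0$. Then $u_0=K*\phi$ is smooth, bounded, and $s$-harmonic in $B_3$, with $u_0(0)=0$ and $\partial_{x_1}u_0(0)>0$. Let $\chi\in C^\infty_c(B_2)$ be equal to $1$ in $B_1$, and let $f_k$ be mollifications of $t_+$ which converge to it uniformly. They satisfy \eqref{Eq:Hypf} and $0\leq f_k'\leq1$.

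For $\kappa>0$ small, independently of $k$, the map
\[
w\mapsto u_0+\kappa\,K*(\chi f_k(w))
\]
is a contraction in $L^\infty(\R^n)$ and preserves the set $\{\norm{w-u_0}_{W^{1,\infty}}\leq C\kappa\}$. Its fixed point $u_k$ is a smooth solution of $\fl u_k=\kappa f_k(u_k)$ in $B_1$. It is stable if $\kappa$ is below the first Dirichlet eigenvalue of $\fl$ in $B_1$.

The functions $u_k$ converge uniformly to a solution of $\fl u=\kappa u_+$ in $B_1$. If $\kappa$ is small, $u$ changes sign in a fixed small ball about the origin, where $\partial_{x_1}u\geq c>0$. Then $\partial_{x_1}u_+$ has a jump on each line of an open family of lines parallel to $e_1$, and so it is not in $H^{1/2}(B_{1/4})$. Hence $u_+\notin H^{3/2}(B_{1/4})$ and, by the equation, $u\notin H^{3/2+2s}(B_{1/2})$. A uniform bound for $\kappa f_k(u_k)$ in $H^{3/2}(B_{1/2})$, or for $u_k$ in $H^{3/2+2s}(B_{1/2})$, would contradict this.
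\end{proof}

\end{document}
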